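\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}

\title{Online Service with Deadlines or Delay\\ on Metrics of Small Aspect Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study clairvoyant online service with deadlines or additive delay on a metric with $n$ points and aspect ratio $\Delta$.
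The best known competitive ratio on general metrics is $O(\log n)$, even when $\Delta$ is polylogarithmic in $n$.

For deadlines, we prove that every metric admits a randomized algorithm with ratio $O(\log^2\Delta\,(\log\log n)^2)$.
This is an exponential improvement on all metrics of polylogarithmic aspect ratio, including expanders and hypercubes.
The algorithm uses no tree embedding.
Its analysis combines forecasts of the offline server with an extremal bound for ordered graphs.

The dependence on $n$ cannot be removed.
For every integer $\Delta\ge2$ and every $\varepsilon>0$, we construct a metric of aspect ratio at most $\Delta$ on which no randomized algorithm has ratio below $(1-\varepsilon)\Delta$.
This holds for deadlines and also when every request pays its waiting time.
Consequently, the optimal ratio as a function of $\Delta$ alone is $\Theta(\Delta)$, and the optimal ratio for deadlines at polylogarithmic aspect ratio is $(\log\log n)^{\Theta(1)}$.
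\end{abstract}

\section{Introduction}
\label{sec:introduction}

In online service with delay, introduced by Azar, Ganesh, Ge, and Panigrahi~\cite{AGGP}, requests appear over time in a metric space and one server must visit them.
The server pays for the distance it travels, and each request adds its own delay cost.
In the special case of deadlines, a request waits for free until a time announced at its arrival and must be served by then.
Touitou~\cite{Tou23} gave an $O(\log n)$-competitive algorithm for both versions on every $n$-point metric.

Lu, Ren, Liu, and Tang~\cite{LRLT} recently showed that the problem becomes much easier if a batch pays only for its longest wait: every metric then admits ratio $20$.
They note that the existence of a constant ratio for the classical objective is unresolved.
A recent account~\cite{BBDST} lists $4$ and $e$ as the best deterministic and randomized lower bounds for that objective.

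The logarithm in the upper bounds has two possible sources.
A metric may have many distance scales, or it may have many points at one scale.
The first quantity is measured by the \emph{aspect ratio} $\Delta$, the largest distance divided by the smallest positive distance.
An expander has $\Delta=O(\log n)$ and hence only $O(\log\log n)$ scales, but embedding it into random trees loses a factor $\Omega(\log n)$.
Is this loss necessary for online service?
Can the ratio be bounded by a slowly growing function of $\Delta$ alone?
We answer both questions in the negative, the first one for deadlines.

For the upper bound, we may assume that the input distribution is known.
The algorithm can then estimate the probability that the offline server stays away from a request until its deadline.
When this probability reaches a threshold, the request attaches itself to a nearby request that is at least as urgent.
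If there is none, it is \emph{promoted} to the next distance scale.
The cost of the algorithm is determined by the number of promotions at each scale.

A promotion can be associated with a nearby movement of the offline server, but one movement may be associated with many promotions.
We control this overlap by representing each promotion as a link between an earlier event and a later event.
The attachment rule prevents two nearby links from each containing the other's promotion time.
\emph{A graph with this local property is sparse.}
Its average degree is $O(\log\log n)$ once the radius of attachment is enlarged by a factor $O(\log\log n)$.
The lower bound shows that such overlap is a real obstacle for every algorithm.

\paragraph{Our contributions.}
The metric is known, deadlines and delay costs are revealed at arrival, and the adversary is oblivious.
Table~\ref{tab:results} summarizes the bounds.

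\begin{enumerate}
\item \emph{An upper bound for deadlines.}
Every metric admits a randomized algorithm with ratio
\begin{equation}
\label{eq:main}
O\bigl(\log^2\Delta\,(\log\log n)^2\bigr)
\end{equation}
(Theorem~\ref{thm:upper}).
This is $o(\log n)$ whenever $\log\Delta=o(\sqrt{\log n}/\log\log n)$.
It is $O((\log\log n)^4)$ on every unweighted graph of polylogarithmic diameter.

\item \emph{The optimal ratio in terms of the aspect ratio.}
No randomized algorithm has ratio below $(1-\varepsilon)\Delta$ on all metrics of aspect ratio at most $\Delta$ (Theorem~\ref{thm:lower}).
The bound holds for deadlines and for unit-rate delay.
In particular, the constant ratio of~\cite{LRLT} is lost when the maximum waiting time of a batch is replaced by the sum.
A deterministic rule that ignores all distances achieves $O(\Delta)$ (Proposition~\ref{prop:trivial}).

\item \emph{The dependence on the number of points.}
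The lower bound needs only $\log\log n=O(\Delta\log\Delta)$.
Thus the optimal ratio for deadlines is polynomially related to $\log\log n$ throughout the range $\log\log n\le\Delta\le(\log n)^{O(1)}$ (Corollary~\ref{cor:range}).
\end{enumerate}

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Metrics & Requests & Previous bound & This paper\\
\midrule
All & deadlines & $O(\log n)$ & $O(\log^2\Delta\,(\log\log n)^2)$\\
$\Delta\le(\log n)^{O(1)}$ & deadlines & $O(\log n)$ & $O((\log\log n)^4)$\\
$\Delta\le\log\log n$ & deadlines or delay & $\Omega(1)$ & $\Omega(\log\log n/\log\log\log n)$\\
Given $\Delta$, any $n$ & deadlines or delay & $\Omega(1)$ and $O(\Delta)$ & $\Theta(\Delta)$\\
\bottomrule
\end{tabular}
\caption{Worst-case randomized competitive ratios.}
\label{tab:results}
\end{table}

\paragraph{Scope of the results.}
We prove~\eqref{eq:main} only for deadlines, not for general delay functions.
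The algorithm is obtained from a minimax and compactness argument, and we make no claim about computing it efficiently.
For polynomially large aspect ratio, $O(\log n)$ remains the better bound.
The lower bound metrics are not trees.

\paragraph{Related work.}
\emph{Online service.}
The first algorithms for general metrics used tree embeddings and had ratios $O(\log^4n)$~\cite{AGGP} and $O(\log^2n)$~\cite{AT19}.
Touitou's deterministic algorithm~\cite{Tou23} adapts the request levels of Azar and Touitou~\cite{AT20}.
Our requests also have levels, although ours measure distance rather than a service budget.
The potential used for the server's position is analogous to the one in~\cite{Tou23}.
On uniform metrics, Krneti\'c et al.~\cite{KMWW} obtained ratio $3$ for one server, which already implies the bound $O(\Delta)$ for delay.
Bienkowski et al.~\cite{BBDST} proved that the nonclairvoyant ratio on a uniform line is $\Theta(\log n/\log\log n)$.

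\emph{Lower bounds with delay.}
Superconstant clairvoyant lower bounds are known for set cover with delay~\cite{ACKT} and for node-weighted and directed network design~\cite{Tou21}.
Those constructions are recursive and release requests that outlast a smaller instance.
We borrow this pattern.
Our additional task is to realize it in an undirected metric with bounded distances, which we do by gluing copies of a graph at well separated vertices.

\emph{Forecasts and ordered graphs.}
Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS} develop the method of passing to a known input distribution by minimax and following the posterior of the offline optimum.
Section~\ref{subsec:minimax} is an instance of that reduction.
Our counting bound is related in spirit to extremal results on graphs without short self-crossing paths~\cite{PPTT,Tardos}; we give a direct proof.

\paragraph{Organization.}
Section~\ref{sec:model} fixes the model.
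Section~\ref{sec:tools} introduces the forecasts and proves the counting bound.
Sections~\ref{sec:algorithm} and~\ref{sec:analysis} describe and analyze the algorithm.
Section~\ref{sec:lower}, which can be read independently of them, proves the lower bound.
Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}
\label{sec:model}

\paragraph{Requests and costs.}
Let $(X,d)$ be a metric with $n\ge4$ points, scaled so that all positive distances lie in $[1,\Delta]$, where $\Delta\ge2$.
Write $B(x,r)=\{z\in X:d(x,z)\le r\}$.
Logarithms have base two unless indicated.

An input is a finite set of requests.
Request $q$ has a location $x(q)$ and an arrival time $a(q)$.
The server starts at $s_0$ and follows instantaneous walks, paying their lengths.
It serves all pending requests at the listed points of a walk and at the point where it rests.
Arrivals precede movement at the same time.
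With \emph{deadlines}, request $q$ must be served by a time $b(q)\ge a(q)$ that is revealed at arrival, and only movement is charged.
With \emph{delay}, each request also pays a continuous, nondecreasing, unbounded function of its waiting time that vanishes at zero.
\emph{Unit-rate delay} is the case in which this cost equals the waiting time.

\paragraph{Competitive guarantees.}
Let $\OPT(I)$ and $\ALG(I)$ denote the optimal and online costs on input $I$.
A randomized algorithm is $\rho$-competitive if $\E[\ALG(I)]\le\rho\OPT(I)$ for every fixed $I$.
Our upper bounds have no additive term, and our lower bounds hold even if one is allowed.

\section{Forecasts and a Counting Bound}
\label{sec:tools}

Sections~\ref{sec:tools}--\ref{sec:analysis} concern deadlines.
We first reduce to a known input distribution and arrange that the algorithm's forecasts grow slowly.
We then prove the combinatorial bound used to count promotions.

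\subsection{Reduction to a known distribution}
\label{subsec:minimax}

\begin{lemma}
\label{lem:minimax}
Fix the metric and $s_0$.
Suppose that, for every finitely supported distribution on inputs, some randomized online algorithm satisfies $\E[\ALG]\le\rho\,\E[\OPT]$.
Then there is a $\rho$-competitive randomized online algorithm.
\end{lemma}

\begin{proof}
Any online algorithm can postpone each walk until the next deadline of a request in the input, concatenate the postponed walks, and shortcut repeated visits.
This preserves feasibility and does not increase cost.
Hence we may restrict each input to a finite set of feasible schedules: those that move only at its deadlines, along walks with at most $n+1$ listed points.

A randomized online algorithm now assigns to each input a distribution on these schedules.
The only requirement is that inputs with the same arrivals through time $t$ induce the same distribution of moves through time $t$.
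These requirements are linear equations, so the algorithms form a compact convex subset of a product of simplices.
For each $I$, the quantity $\E[\ALG(I)]-\rho\OPT(I)$ is continuous and affine on this set.
By the hypothesis and the minimax theorem, for any finite family of inputs there is one algorithm making all these quantities nonpositive.
Compactness gives one algorithm for all inputs.
\end{proof}

From now on, fix a finitely supported distribution.
Call the arrival times and deadlines occurring in its support \emph{steps}, and number them $1,2,\ldots$ in order.
For each input, fix an optimal schedule that moves only at steps.
Let $W_t$ be its walk in step $t$, including both endpoints; it consists of one point if the server rests.
We refer to this schedule as the \emph{offline server}.
Our algorithm knows the distribution and these schedules, but not the realized input.
On inputs outside the support it may behave in any feasible way.

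\subsection{Revealing the input gradually}
\label{subsec:instants}

Let $\eta$ be the reciprocal of a positive integer.
We divide each step into \emph{instants}, all occurring at the same real time.
The step has a reading stage followed by an execution stage.
The algorithm will base its decisions on a filtration $(\F_u)$ indexed by instants.
It records the coin tosses described next and the arrivals of all steps whose reading stage is complete.

\paragraph{Reading.}
Let $A_t$ be the set of arrivals in step $t$, and let $\pi$ be its conditional distribution given the current information.
While $\pi$ is not a point mass, choose two values $A',A''$ of positive probability, keeping the same pair until one of them has probability zero.
Put $\gamma=\min\{\eta,\pi(A'),\pi(A'')\}$ and toss a coin that shows heads with probability
\[
\frac12\left(1+\gamma\,\frac{\mathbf 1\{A_t=A'\}-\mathbf 1\{A_t=A''\}}{\pi(A_t)}\right).
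\]
The algorithm can generate this toss because it has received $A_t$.
Each toss creates one instant.
By Bayes' rule, the two outcomes are equally likely given the current information, and they transfer mass $\gamma$ between $A'$ and $A''$ in opposite directions.
With probability at least $2^{-1/\eta}$, one of the two values is eliminated within the next $1/\eta$ tosses.
Thus the stage ends almost surely, and $A_t$ is then determined by the tosses.

\paragraph{Execution.}
This stage has instants numbered $0,1,\ldots,1/\eta$ and reveals no information.
The requests in $A_t$ are \emph{created} at the beginning of its instant $0$.
Let $U_t$ be uniform on $\{1,\ldots,1/\eta\}$, independent of everything else and never revealed.
We regard $W_t$ as being performed between instants $U_t-1$ and $U_t$ of this stage.

\paragraph{Forecasts.}
Let $o_u$ be the offline position at instant $u$.
Suppose that $q$ has been created and that $u$ belongs to step $b(q)$ or an earlier step.
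Let $Z_u(q)$ consist of $o_u$ and all points of the offline walks performed after $u$, through step $b(q)$.
The \emph{forecast} of $q$ at radius $r$ is
\begin{equation}
\label{eq:forecast}
v_u(q,r)=\Pr\bigl[Z_u(q)\cap B(x(q),r)=\varnothing\mid\F_u\bigr].
\end{equation}
It is nonincreasing in $r$ and equals zero for $r\ge\Delta$.

\begin{lemma}
\label{lem:slow}
Every forecast of $q$ is zero when $q$ is created, and increases by at most $\eta$ from one instant to the next.
\end{lemma}

\begin{proof}
At creation, $Z_u(q)$ contains $x(q)$ because the offline schedule is feasible.
A toss leaves the event in~\eqref{eq:forecast} unchanged.
Given $A_t$ and the preceding information, the toss is independent of that event.
It changes the conditional distribution of $A_t$ by at most $\eta$ in total variation, and hence changes the forecast by at most $\eta$.
Between execution instants $i-1$ and $i$, the information is unchanged and the event can change only if $U_t=i$.
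This has conditional probability $\eta$.
At all other transitions, neither the event nor the information changes.
\end{proof}

\subsection{A counting bound for links}
\label{subsec:links}

Consider a finite set $V$ of \emph{vertices} and a finite set $E$ of \emph{links}, each with a location in a metric space.
A link $e$ has a first vertex $g(e)$, a \emph{center} $p(e)$, and a last vertex $h(e)$.
All vertices and centers are distinct integers in $[1,T]$, and $g(e)<p(e)<h(e)$.
We call $[g(e),p(e)]$ and $[p(e),h(e)]$ the \emph{left} and \emph{right parts} of $e$.

\begin{lemma}[Counting bound]
\label{lem:links}
Let $k$ be an integer with $2^k>1+\log T$.
Suppose that both vertices of every link are located within distance $r$ of that link.
Suppose also that any two links $e,f$ within distance $8kr$ of each other, with $p(e)<p(f)$, satisfy
\begin{equation}
\label{eq:separation}
p(e)<g(f)\qquad\text{or}\qquad h(e)<p(f).
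\end{equation}
Then $|E|\le6k|V|$.
\end{lemma}

\begin{proof}
The hypotheses are invariant under reversing time.
We may therefore assume that the set $E_0$ of links with $p(e)-g(e)\ge h(e)-p(e)$ contains at least half of $E$.
Links sharing a vertex are within distance $2r$.
By~\eqref{eq:separation}, links with the same first vertex have disjoint right parts, and links with the same last vertex have disjoint left parts.

For $i=0,\ldots,k-1$, obtain $E_i'$ from $E_i$ by deleting, at every vertex, the link with the smallest center among those ending there.
Obtain $E_{i+1}$ from $E_i'$ by deleting, at every vertex, the two links with the largest centers among those starting there (or all of them, if there are fewer).
At most $3k|V|$ links are deleted in total, so it suffices to prove that $E_k$ is empty.

Suppose that $e_0\in E_k$, and put $w=h(e_0)$.
We construct sets $S_i\subseteq E_{k-i}$ of at least $2^i$ links, all within distance $4ir$ of $e_0$ and all containing $w$ in their right parts.
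Start with $S_0=\{e_0\}$.
For $e\in S_i$ with $i<k$, there are two links $f\in E'_{k-i-1}$ with $g(f)=g(e)$ and $p(f)>p(e)$.
Each satisfies
\[
g(f)<p(e)\le w\le h(e)<p(f).
\]
For each such $f$, there is a link $e'\in E_{k-i-1}$ with $h(e')=h(f)$ and $p(e')<p(f)$.
It satisfies $p(e')<g(f)<w<h(e')$ and lies within distance $4r$ of $e$.
Put $e'$ in $S_{i+1}$.
The link $e'$ determines $f$, since only one link ending at $h(e')$ can contain $w$ in its left part.
Similarly, $f$ determines $e$, since only one link starting at $g(f)$ can contain $w$ in its right part.
Hence $|S_{i+1}|\ge2|S_i|$.

Order the links of $S_k$ as $e_1,\ldots,e_m$ by increasing center.
They are pairwise within distance $8kr$, and $p(e_{i+1})<w\le h(e_i)$.
Thus~\eqref{eq:separation} gives $p(e_i)<g(e_{i+1})$.
Since $e_{i+1}\in E_0$ and $h(e_{i+1})\ge w$,
\[
w-p(e_i)>\bigl(w-p(e_{i+1})\bigr)+\bigl(p(e_{i+1})-g(e_{i+1})\bigr)\ge2\bigl(w-p(e_{i+1})\bigr).
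\]
As $w-p(e_m)\ge1$, we obtain $m\le1+\log T<2^k$, a contradiction.
\end{proof}

\section{An Online Algorithm from the Forecasts}
\label{sec:algorithm}

The algorithm keeps its server at a home that follows the likely offline position.
It organizes the requests into rooted trees and serves each tree by one closed walk from the home.

\subsection{The home}
\label{subsec:home}

The home $y$ is initially $s_0$.
At instant $u$, it is updated by repeating the following rule until it no longer applies:
\begin{equation}
\label{eq:home}
\text{if }z\ne y\text{ and }\Pr\bigl[d(o_u,z)\le d(y,z)/4\mid\F_u\bigr]\ge3/4,\text{ move the home to }z.
\end{equation}
Let $H$ be the total distance traveled by the home.

\begin{lemma}
\label{lem:home}
Each update terminates, and $\E[H]\le8\,\E[\OPT]$.
After the update at instant $u$, if $r>0$ and $\Pr[d(o_u,z)\le r\mid\F_u]\ge3/4$, then $d(y,z)<4r$.
\end{lemma}

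\begin{proof}
Consider a move of length $\ell\ge1$ from $y$ to $z$.
With conditional probability at least $3/4$, it decreases the distance to $o_u$ by at least $\ell/2$.
Otherwise it increases that distance by at most $\ell$.
Thus $\E[d(y,o_u)\mid\F_u]$ decreases by at least $\ell/8$, which proves termination.
Between updates, the distance from the home to the offline server increases by at most the offline movement.
This distance is initially zero and always nonnegative.
Summing expectations over instants gives $\E[H]/8\le\E[\OPT]$.
The last assertion holds because~\eqref{eq:home} no longer applies.
\end{proof}

\subsection{Levels and attachments}
\label{subsec:levels}

Let $k\ge1$ be an integer, to be chosen in Section~\ref{subsec:ratio}.
Set $D=\lceil\log_8(600k\Delta)\rceil$ and $\eta=1/(16D)$.
For $0\le j\le D$, define
\begin{equation}
\label{eq:parameters}
\sigma_j=\frac{8^j}{600k},\qquad R_j=300k\,\sigma_j,\qquad \theta_j=\frac18+2j\eta.
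\end{equation}
Thus $R_0=1/2$, $\sigma_D\ge\Delta$, and $1/8\le\theta_j\le1/4$.

A request starts as a \emph{root} of level $0$, forming a tree by itself.
It stops being a root when it is attached to another root or when its tree is served.
Requests served incidentally along the way remain in the algorithm's records.
A root $q$ of level $j$ is \emph{ripe} at instant $u$ if
\[
v_u(q,\sigma_j)\ge\theta_j.
\]
A root of level $D$ is never ripe.
Algorithm~\ref{alg:main} describes one instant; ties are broken by fixed orders.

\begin{algorithm}[htb]
\caption{Processing an instant $u$ of step $t$}
\label{alg:main}
\begin{algorithmic}[1]
\State Make every request created at $u$ a root of level $0$
\State Update the home $y$ by~\eqref{eq:home}
\While{some root $q$, of level $j$, is ripe}
  \If{$d(y,x(q))\le R_j$}
    \State Serve the tree of $q$ and return to $y$
  \ElsIf{another root $q'$ has $b(q')\le b(q)$ and $d(x(q),x(q'))\le R_j$}
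    \State Attach $q$, with its tree, as a child of $q'$
  \Else
    \State \emph{Promote} $q$ to level $j+1$
  \EndIf
\EndWhile
\If{$u$ is the last instant of step $t$}
  \State For every root with deadline $t$, serve its tree and return to $y$\label{line:deadline}
\EndIf
\end{algorithmic}
\end{algorithm}

Let $n_j$ be the number of promotions from level $j$ to level $j+1$.

\begin{lemma}
\label{lem:cost}
The algorithm is feasible.
A root of level $j$ served in line~\ref{line:deadline} is within distance $4\sigma_j$ of the home.
Moreover,
\begin{equation}
\label{eq:cost}
\ALG\le H+2\sum_{j=0}^{D-1}R_{j+1}n_j.
\end{equation}
\end{lemma}

\begin{proof}
A root has the earliest deadline in its tree, so line~\ref{line:deadline} ensures feasibility.
For a root $q$ served there, $Z_u(q)=\{o_u\}$ and $q$ is not ripe.
Hence $\Pr[d(o_u,x(q))\le\sigma_j\mid\F_u]\ge3/4$, and Lemma~\ref{lem:home} gives the claimed distance.

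Each request is therefore connected exactly once, to its parent or to the home, by an edge of length at most $R_j$, where $j$ is its final level.
Service traverses this edge twice.
If $j=0$, the edge has length zero because $R_0<1$.
Otherwise we charge it to the request's last promotion.
\end{proof}

\section{Further Analysis: Counting Promotions}
\label{sec:analysis}

Fix a level $j<D$ and write $\sigma=\sigma_j$.
Until Section~\ref{subsec:ratio}, a promotion means a promotion from level $j$.
We associate most promotions with one earlier and one later event, and then apply Lemma~\ref{lem:links}.

\subsection{Marks and confirmed promotions}

Process the trajectories of the offline server and of the home separately.
For each, keep an \emph{anchor}, initially $s_0$.
Whenever the trajectory reaches a point farther than $\sigma/4$ from its anchor, make this point the new anchor.
At that moment place two \emph{marks}, one at the old anchor and one at the new anchor.
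The trajectory travels more than $\sigma/4$ per change of anchor.
By Lemma~\ref{lem:home}, the total number $\mu$ of marks satisfies
\begin{equation}
\label{eq:marks}
\E[\mu]\le\frac8\sigma\,\E[\OPT+H]\le\frac{72}\sigma\,\E[\OPT].
\end{equation}
We use one property of the marks.
\begin{quote}
$(\ast)$\quad If a trajectory is at $z$ and later at $z'$, with $d(z,z')>\sigma/2$, then between these moments it places a mark within $\sigma/4$ of $z$ and a mark within $\sigma/4$ of $z'$.
\end{quote}
Indeed, the anchor must change in between, and the first and last changes provide the two marks.
We order creations, marks, and actions of the algorithm chronologically.
In particular, the marks of a home update precede the promotions at the same instant.

Suppose that $q$ is promoted at instant $p$.
Let $p^+$ be the instant at which it next is promoted, attached, or served.
Call the promotion \emph{confirmed} if a mark within distance $33\sigma$ of $x(q)$ is placed after the promotion and before this next action.

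\begin{lemma}
\label{lem:confirmed}
Given $\F_p$, a promotion at instant $p$ is confirmed with probability at least $\eta$.
\end{lemma}

\begin{proof}
No root is ripe at its creation or at the end of an instant.
At the instant preceding $p$, the request $q$ was therefore a root of some level $i\le j$, and its forecast at radius $\sigma\ge\sigma_i$ was below $\theta_i\le\theta_j$.
Lemma~\ref{lem:slow} gives
\begin{equation}
\label{eq:start}
v_p(q,\sigma)\le\theta_j+\eta<\theta_{j+1}.
\end{equation}
Thus $q$ is not ripe at level $j+1$ at instant $p$.
The home is then farther than $R_j>4\sigma_{j+1}$ from $x(q)$, so $q$ is not served in line~\ref{line:deadline} at that instant either.
Hence $p^+>p$.

Let $G$ be the event that $q$ is ripe at level $j+1$ at instant $p^+$.
If $G$ fails, $q$ is served in line~\ref{line:deadline}, with the home within $32\sigma$ of $x(q)$.
The home was farther than $300\sigma$ from $x(q)$ at instant $p$, so $(\ast)$ confirms the promotion.

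Let $Y_0$ be the event that $Z_p(q)$ misses $B(x(q),\sigma)$, and let $Y_1$ be the event that $Z_{p^+}(q)$ misses $B(x(q),8\sigma)$.
On $Y_1\setminus Y_0$, the offline server is in the smaller ball at some moment from $p$ to $p^+$, and is outside the larger ball at $p^+$.
Again $(\ast)$ confirms the promotion.

The instant $p^+$ is a stopping time, and on $G$ we have $\Pr[Y_1\mid\F_{p^+}]\ge\theta_{j+1}$.
Consequently, $\Pr[G^c\cup Y_1\mid\F_p]\ge\theta_{j+1}$.
By~\eqref{eq:start}, the probability of confirmation is at least $\theta_{j+1}-(\theta_j+\eta)=\eta$.
\end{proof}

\subsection{Primary promotions and links}

Consider the promotions in order.
Call the promotion of $q$ \emph{primary} if no earlier primary promotion took place after the creation of $q$ and within distance $\sigma$ of $x(q)$.
Let $\nu$ be the number of primary promotions.

\begin{lemma}
\label{lem:primary}
We have $\E[\nu]\le8\,\E[\mu]$.
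\end{lemma}

\begin{proof}
Suppose that $q$ has a primary promotion at instant $p$; this is determined by $\F_p$.
Since $q$ is ripe, $Z_p(q)$ misses $B(x(q),\sigma)$ with conditional probability at least $1/8$.
In that case, the offline server visited $x(q)$ between the creation of $q$ and instant $p$, and is outside this ball at $p$.
By $(\ast)$, a mark within $\sigma/4$ of $x(q)$ was placed between the creation and the promotion of $q$.
Assign the promotion to this mark.

If two primary promotions were assigned to one mark, their locations would be within distance $\sigma/2$.
Both requests would have been created before the mark and promoted after it.
The later promotion would then not be primary.
Thus each mark is used at most once, and taking expectations proves the lemma.
\end{proof}

Every confirmed promotion that is not primary now defines a link $e$, located at the promoted request $q$.
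Its center $p(e)$ is the promotion itself.
Its first vertex $g(e)$ is a primary promotion witnessing that it is not primary.
Its last vertex $h(e)$ is a confirming mark.
Both vertices lie within $33\sigma$ of $x(q)$.

\begin{lemma}
\label{lem:separation}
Any two links $e,f$ within distance $R_j$, with $p(e)<p(f)$, satisfy~\eqref{eq:separation}.
\end{lemma}

\begin{proof}
Let $q$ and $q'$ be the requests of $e$ and $f$, and suppose that $g(f)<p(e)$.
The request $q'$ was created before $g(f)$ and is still a root at $p(f)$.
It was therefore a root at $p(e)$.
Since $q$ was promoted rather than attached to $q'$, we have $b(q)<b(q')$.
Since $q'$ was later promoted rather than attached to $q$, the request $q$ is no longer a root at $p(f)$.
Thus the next action on $q$ after its promotion precedes $p(f)$, and so does the mark $h(e)$.
\end{proof}

\subsection{Competitive ratio}
\label{subsec:ratio}

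Lemma~\ref{lem:links} needs a bound on the number of events.
We obtain it by cutting the execution into groups of $Q=24kn/\eta=384knD$ promotions.
These groups appear only in the analysis.

\begin{lemma}
\label{lem:promotions}
If $2^k>1+\log(2Q+2n)$, then $\E[n_j]=O(kD/\sigma_j)\,\E[\OPT]$.
\end{lemma}

\begin{proof}
Place a boundary immediately after every $Q$th promotion that is followed by another promotion.
There are at most $n_j/Q$ boundaries.
On each side of each boundary, add one new vertex at every point of $X$.

A link belongs to the group containing its center.
If its first vertex precedes the group's left boundary, replace it by the group's new left vertex at the link's location.
Treat a last vertex beyond the right boundary in the same way.
These replacements do not change the order between a link's vertices and the centers in its group.
Thus~\eqref{eq:separation} still holds within each group, and each vertex is now used in only one group.

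A group involves at most $Q$ promotions, $Q$ marks, and $2n$ new vertices.
Number these events chronologically by integers up to $T=2Q+2n$.
Apply Lemma~\ref{lem:links} with $r=33\sigma$, which is allowed by Lemma~\ref{lem:separation} because $8kr\le R_j$.
Summing over groups, the number of links is at most $6k(\nu+\mu+2n\cdot n_j/Q)$.

A confirmed promotion is primary or defines a link.
Lemmas~\ref{lem:confirmed} and~\ref{lem:primary} and the choice of $Q$ therefore give
\[
\eta\,\E[n_j]\le(6k+1)\,\E[\nu]+6k\,\E[\mu]+\frac{12kn}{Q}\,\E[n_j]
\le62k\,\E[\mu]+\frac\eta2\,\E[n_j].
\]
The number $n_j$ is at most the number of requests, so its expectation is finite.
Rearranging and using~\eqref{eq:marks} finishes the proof.
\end{proof}

\begin{theorem}
\label{thm:upper}
On every metric with $n$ points and aspect ratio at most $\Delta$, online service with deadlines has a randomized algorithm with competitive ratio $O(\log^2\Delta\,(\log\log n)^2)$.
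\end{theorem}

\begin{proof}
Let $k=\lceil\log\log n\rceil+c$, where $c$ is a sufficiently large absolute constant.
If $\Delta<k$, Proposition~\ref{prop:trivial} below gives ratio $O(k)$.
If $\Delta>2^n$, the $O(\log n)$-competitive algorithm of Touitou~\cite{Tou23} suffices.
Assume that $k\le\Delta\le2^n$.
Then $D=O(\log\Delta)$ and $D\le n+5$, so $\log(2Q+2n)\le\log k+O(\log n)$.
The hypothesis of Lemma~\ref{lem:promotions} therefore holds for large enough $c$.

Since $R_{j+1}=2400k\,\sigma_j$, Lemmas~\ref{lem:home}, \ref{lem:cost}, and~\ref{lem:promotions} yield
\[
\E[\ALG]\le8\,\E[\OPT]+\sum_{j=0}^{D-1}O(k\sigma_j)\cdot O(kD/\sigma_j)\,\E[\OPT]
=O(k^2D^2)\,\E[\OPT].
\]
This holds for every finitely supported distribution, and Lemma~\ref{lem:minimax} proves the theorem.
\end{proof}

\section{Lower Bounds}
\label{sec:lower}

We release requests repeatedly at a point and stop at a random time.
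Serving the point after every release is expensive.
Waiting until the releases stop is also expensive, because by then the point is far from every other point that needs immediate attention.
The offline server knows the last release and serves the point as a cheap detour on a trip shared by many such points.

\begin{theorem}
\label{thm:lower}
For every integer $\Delta\ge2$ and every $0<\varepsilon<1/5$, there is a metric of aspect ratio at most $\Delta$ on which every randomized online algorithm has competitive ratio at least $(1-5\varepsilon)\Delta$.
This holds both for deadlines and for unit-rate delay.
For fixed $\varepsilon$, the number $n$ of points satisfies $\log\log n=O(\Delta\log\Delta)$.
\end{theorem}

Throughout the construction, put
\[
K=\lceil\Delta/\varepsilon^2\rceil,\qquad \Lambda=\lceil2K\Delta/\varepsilon\rceil,\qquad W=(K\Lambda)^\Delta.
\]

\subsection{The metric}

We build unweighted graphs $G_0,G_1,\ldots$ whose vertices are \emph{hubs} and \emph{terminals}.
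Every terminal is \emph{assigned} to exactly $K$ hubs.
The edges make each hub, together with its assigned terminals, a clique.
The \emph{load} of a hub is its number of assigned terminals and will never exceed $\Lambda$.
Hence all degrees are at most $K\Lambda$, and at most $W$ vertices are at distance less than $\Delta$ from any vertex.

The graph $G_0$ is a single hub.
Given $G_\ell$, stop if its average load is at least $\Lambda/2$.
Otherwise, more than half of its hubs have load less than $\Lambda$.
Among these, choose a maximal set $S$ with pairwise distances at least $\Delta$.
It contains at least a $1/(2W)$ fraction of all hubs.
Form $G_{\ell+1}$ from $K$ disjoint copies of $G_\ell$ by adding, for each $s\in S$, a new terminal assigned to the $K$ copies of $s$.

Each round increases the average load by at least $1/(2W)$.
The construction therefore stops at a graph $G_L$ with $L\le\Lambda W$.
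It has $N=K^L$ hubs and $M$ terminals, where
\begin{equation}
\label{eq:many}
M\ge\frac{\Lambda N}{2K}\ge\frac{\Delta N}{\varepsilon}.
\end{equation}
Our metric is the distance in $G_L$ truncated at $\Delta$; disconnected vertices have distance $\Delta$.
Its size is at most $(1+\Lambda)K^{\Lambda W}$, as claimed in the theorem.

A \emph{block} is one of the copies of a graph $G_\ell$, $\ell\ge1$, from which $G_L$ is built, including $G_L$ itself.
Its \emph{children} are its $K$ copies of $G_{\ell-1}$, and its \emph{own terminals} are those added in its last round.
There are at most $N$ blocks, and every terminal is an own terminal of exactly one block.

\begin{lemma}
\label{lem:far}
Any two own terminals of a block are at distance $\Delta$.
\end{lemma}

\begin{proof}
Map $G_{\ell+1}$ to $G_\ell$ by sending each copied vertex to its original and each new terminal to its hub $s\in S$.
Adjacent vertices are sent to adjacent or equal vertices, so the map does not increase distances.
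Thus the new terminals have pairwise distances at least $\Delta$ in $G_{\ell+1}$.
The same map shows that each copy of $G_\ell$ is isometric in $G_{\ell+1}$.
Later rounds therefore preserve these distances.
\end{proof}

\subsection{The input}

We assign time intervals recursively, starting with $[0,1)$ for $G_L$.
Suppose that a block receives the interval $[\alpha,\alpha+3\lambda)$.
Put
\[
m=\lceil\Delta/\lambda\rceil,\qquad \tau=\min\bigl\{\lambda/K,\ \varepsilon/(K^2m)\bigr\}.
\]
Its $i$th \emph{early slot}, for $1\le i\le K$, is $[\alpha+(i-1)\tau,\alpha+i\tau)$.
Also fix $K$ disjoint half-open \emph{late slots} inside $(\alpha+2\lambda,\alpha+3\lambda)$.

Choose $J$ uniformly from $\{1,\ldots,K\}$, independently for each block.
The $i$th child receives the $i$th early slot if $i\le J$, and the $i$th late slot otherwise.
At the start of each of the first $J$ early slots, release $m$ requests at every own terminal of the block.
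In the deadline version, all these requests have deadline $\alpha+2\lambda$.
A single hub receives an interval but generates no requests.

Call $[\alpha+J\tau,\alpha+2\lambda]$ the block's \emph{gap}.
It lies in the block's interval and avoids the intervals of its children.
Hence the gaps of distinct blocks are disjoint.
The input through the end of early slot $i$ is the same for all values $J\ge i$, when the choices of the other blocks are fixed.

\subsection{Offline and online costs}

\begin{lemma}
\label{lem:offline}
Every realization satisfies $\OPT\le(1+2\varepsilon)M$.
\end{lemma}

\begin{proof}
For each terminal, select its assigned hub in the $J$th child of its block.
That hub's interval lies within early slot $J$.
At the start of each hub's interval, the offline server moves to the hub and then visits all terminals that selected it.
These terminals form a clique with the hub, so total movement is at most $\Delta N+M$.

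Every terminal is visited after its last release and before its deadline.
With unit-rate delay, its at most $Km$ requests each wait at most $K\tau$, at total cost at most $\varepsilon$.
The lemma follows from~\eqref{eq:many}.
\end{proof}

\begin{lemma}
\label{lem:online}
Every deterministic online algorithm satisfies $(1+\varepsilon)\,\E[\ALG]\ge(1-2\varepsilon)\Delta M$.
\end{lemma}

\begin{proof}
The server \emph{enters} a point when it moves there from another point, at cost at least one.
For a terminal $x$, consider the slots and the value $J$ of its block.
Let $\pi_{x,i}$ be the probability that the server enters $x$ during early slot $i$, conditioned on $J\ge i$.
Since the algorithm is online, conditioning on $J=i$ gives the same probability.
Counting these entries gives
\begin{equation}
\label{eq:entries}
\E[\ALG]\ge\sum_x\sum_{i=1}^K\frac{K-i+1}{K}\,\pi_{x,i}.
\end{equation}

Call $x$ \emph{anticipated} if the server enters it during early slot $J$.
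There are at most $\varepsilon K$ indices with $K-i+1\le\varepsilon K$.
Applying~\eqref{eq:entries} to the other indices bounds the expected number of anticipated terminals by
\begin{equation}
\label{eq:anticipated}
\sum_x\sum_{i=1}^K\frac{\pi_{x,i}}K\le\varepsilon M+\frac{\E[\ALG]}{\varepsilon K}.
\end{equation}

Suppose that a block has $U$ own terminals that are not anticipated.
The server occupies at most one of them when early slot $J$ begins.
At each of the others, the last $m$ requests are still pending when the gap begins.
With deadlines, all these terminals must be visited during the gap.
With delay, a terminal not visited during the gap incurs waiting cost at least $m\lambda\ge\Delta$.
By Lemma~\ref{lem:far}, the movement in the gap and the delay at these terminals together cost at least $\Delta(U-2)$.

The gaps are disjoint, and there are at most $N$ blocks.
Summing and using~\eqref{eq:anticipated},
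\[
\E[\ALG]\ge\Delta\left((1-\varepsilon)M-\frac{\E[\ALG]}{\varepsilon K}-2N\right).
\]
Finally, $\Delta/(\varepsilon K)\le\varepsilon$, and~\eqref{eq:many} gives $2N\le\varepsilon M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fixing the random bits extends Lemma~\ref{lem:online} to randomized algorithms.
Together with Lemma~\ref{lem:offline}, it gives an input with ratio at least
\[
\frac{(1-2\varepsilon)\Delta}{(1+\varepsilon)(1+2\varepsilon)}\ge(1-5\varepsilon)\Delta.
\]
Neither lemma depends on the initial position or on earlier requests.
Repeating the input independently in consecutive unit intervals therefore rules out any additive constant.
\end{proof}

\subsection{Matching upper bounds}

The following folklore-type rule shows that Theorem~\ref{thm:lower} is tight up to a constant factor.

\begin{proposition}
\label{prop:trivial}
For deadlines or delay, there is a deterministic $4(\Delta+1)$-competitive algorithm on every metric of aspect ratio at most $\Delta$.
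\end{proposition}

\begin{proof}
Move directly to $x$ when a pending request there reaches its deadline, or when the pending requests there have accumulated delay one.
Each move costs at most $\Delta+1$, including that delay.
Fix any feasible offline schedule, of cost $C$, and order its moves before online moves at the same time.

Consider an online move to $x$ at time $t$.
Let $t'$ be the time when the online server last left $x$, or $-\infty$ if it never did.
The requests served by this move arrived in $(t',t]$.
Call the move \emph{paid} if the offline server enters or leaves $x$ during $(t',t]$, or pays at least one for these requests.
The intervals for a fixed $x$ are disjoint, so there are at most $2C$ paid moves.

If the move is not paid, the offline server stays at $x$ from the end of its moves at $t'$ through time $t$.
In this case $t'$ is finite, since both servers start at $s_0$.
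The preceding online move then occurred in $[t',t]$ and went to a different point, so it is paid.
There are thus at most $4C$ moves in total.
\end{proof}

\begin{corollary}
\label{cor:range}
For deadlines and for delay, the optimal competitive ratio over all metrics of aspect ratio at most $\Delta$ is $\Theta(\Delta)$, with or without randomization.
For deadlines and $\log\log n\le\Delta\le(\log n)^{O(1)}$, the optimal randomized ratio over metrics with at most $n$ points and aspect ratio at most $\Delta$ is
\[
\Omega\!\left(\frac{\log\log n}{\log\log\log n}\right)
\qquad\text{and}\qquad
O\bigl((\log\log n)^4\bigr).
\]
\end{corollary}

\begin{proof}
The first statement combines Theorem~\ref{thm:lower} with Proposition~\ref{prop:trivial}.
For the second, use Theorem~\ref{thm:upper} for the upper bound.
For the lower bound, apply Theorem~\ref{thm:lower} with $\varepsilon=1/10$ and aspect ratio $\lfloor c\log\log n/\log\log\log n\rfloor$, where $c>0$ is a sufficiently small constant.
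\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We separated the effects of distance scales and of the number of points in online service.
With deadlines and few scales, the number of points contributes only a power of $\log\log n$.
This contribution is unavoidable.
When the number of points is unrestricted, no algorithm improves on ignoring the metric by more than a constant factor, whether requests have deadlines or pay their waiting times.

Several questions remain.
Our upper bound uses the fact that the offline server visits every request by its deadline, and extending it to delay requires a way to handle requests that the optimum serves late.
An efficient or deterministic algorithm with a comparable ratio would also be of interest.
One factor $\log\Delta$ in~\eqref{eq:main} comes from spacing the thresholds $\theta_j$, and it may be possible to remove it.
Finally, our results do not decide whether ratio $o(\log n)$ is possible for arbitrary aspect ratio, or whether trees admit a constant ratio for additive delay.

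\begin{thebibliography}{99}

\bibitem{ACKT}
Y.~Azar, A.~Chiplunkar, S.~Kutten, and N.~Touitou.
Set cover with delay -- clairvoyance is not required.
In \emph{Proc. ESA}, 2020.

\bibitem{AGGP}
Y.~Azar, A.~Ganesh, R.~Ge, and D.~Panigrahi.
Online service with delay.
In \emph{Proc. STOC}, pages 551--563, 2017.

\bibitem{AT19}
Y.~Azar and N.~Touitou.
General framework for metric optimization problems with delay or with deadlines.
In \emph{Proc. FOCS}, pages 60--71, 2019.

\bibitem{AT20}
Y.~Azar and N.~Touitou.
Beyond tree embeddings -- a deterministic framework for network design with deadlines or delay.
In \emph{Proc. FOCS}, 2020.

\bibitem{BBDST}
M.~Bienkowski, M.~B\"ohm, Y.~Disser, J.~Sgall, and L.~Thelen.
Tight bounds for non-clairvoyant service with delay on the line.
arXiv:2612.26361, 2026.

\bibitem{KMPS}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
Online algorithms via minimax and posterior matching.
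arXiv:2608.01616, 2026.

\bibitem{KMWW}
P.~Krneti\'c, D.~Melnyk, Y.~Wang, and R.~Wattenhofer.
The $k$-server problem with delays on the uniform metric space.
In \emph{Proc. ISAAC}, pages 61:1--61:13, 2020.

\bibitem{LRLT}
T.~Lu, R.~Ren, S.~Liu, and K.~Tang.
Online service with per-batch maximum delays.
arXiv:2608.18577, 2026.

\bibitem{PPTT}
J.~Pach, R.~Pinchasi, G.~Tardos, and G.~T\'oth.
Geometric graphs with no self-intersecting path of length three.
\emph{European Journal of Combinatorics}, 25(6):793--811, 2004.

\bibitem{Tardos}
G.~Tardos.
Construction of locally plane graphs with many edges.
arXiv:1110.6482, 2011.

\bibitem{Tou21}
N.~Touitou.
Nearly-tight lower bounds for set cover and network design with deadlines/delay.
In \emph{Proc. ISAAC}, 2021.

\bibitem{Tou23}
N.~Touitou.
Improved and deterministic online service with deadlines or delay.
In \emph{Proc. STOC}, pages 761--774, 2023.

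\end{thebibliography}

\end{document}
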